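\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Discontinuous Sampling Functions]{The Sharp Threshold for a Discontinuous Sampling Function to Exclude Absolutely Continuous Spectrum}
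\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Damanik and Killip showed that an ergodic Schr\"odinger operator with potential $f(T^n\omega)$ has no absolutely continuous spectrum if $f$ has an essential discontinuity whose backward orbit consists of points of continuity. We determine how far the last hypothesis can be relaxed. It suffices that the oscillation of $f$ decay along the backward orbit at an exponential rate larger than twice the maximal growth rate of the transfer matrices. The factor two is optimal. In particular, over every irrational rotation there is a function of bounded variation that has jumps and yet produces an interval of absolutely continuous spectrum.

For a dense set of rotations we also construct a Riemann integrable, essentially discontinuous $f$ for which the entire spectrum is almost surely purely absolutely continuous.
\end{abstract}

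\maketitle

\section{Introduction}

Let $\alpha$ be irrational, let $f$ be a bounded real function on $\T=\R/\Z$, and define operators on $\ell^2(\Z)$ by
$$
[H_\omega\phi](n)=\phi(n+1)+\phi(n-1)+f(\omega+n\alpha)\phi(n),\qquad \omega\in\T .
$$
A conjecture of Aubry and of Jitomirskaya and Mandel'shtam \cite{MZ}, as reported in \cite{DK}, says that $H_\omega$ has no absolutely continuous spectrum when $f$ is discontinuous. Damanik and Killip \cite{DK} proved this for finitely many non-removable discontinuities. More generally, their proof applies when some essential discontinuity is preceded on its orbit only by points of continuity. We will extend their theorem to functions that are discontinuous along whole orbits, and show that the extension is sharp. The unrestricted form of the conjecture turns out to be false.

We measure a discontinuity by the \emph{essential oscillation}
\begin{equation}\label{osc}
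\osc(f,\omega)=\lim_{r\downarrow0}\Bigl(\esssup_{B(\omega,r)}f-\essinf_{B(\omega,r)}f\Bigr).
\end{equation}
It is positive exactly when $f$ is essentially discontinuous at $\omega$ in the sense of \cite{DK}. For $f$ of bounded variation it is the size of the jump. Let $\Sigma$ be the almost sure spectrum, $J$ its convex hull, and $\gamma(E)$ the Lyapunov exponent. Put $\gamma_*=\sup_{E\in J}\gamma(E)$.

\begin{theorem}\label{T1}
Let $f$ be Riemann integrable. Suppose that $\osc(f,\omega_0)>0$ and that, for some $c>2\gamma_*$,
$$
\osc(f,\omega_0-n\alpha)=O(e^{-cn})\quad\text{as } n\to+\infty .
$$
Then no $H_\omega$, $\omega\in\T$, has absolutely continuous spectrum.
\end{theorem}

One always has $\gamma_*\le\log(3+\sup f-\inf f)$, and the value of $\gamma_*$ for $\lambda f$ tends to zero with $\lambda$. Thus superexponential decay suffices at every non-zero coupling, and any exponential decay suffices at small non-zero coupling.

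The factor $2$ cannot be lowered, for any frequency or any size of $\gamma_*$.

\begin{theorem}\label{T2}
Let $\alpha$ be any irrational number and let $0<\eps<\kappa$. There is a function $f$ of bounded variation with the following properties.
\begin{enumerate}
\item[(i)] It has a jump at $0$, it is continuous off the orbit of $0$, and $\osc(f,n\alpha)=O(e^{-(2\kappa-\eps)|n|})$.
\item[(ii)] $\gamma_*\le\kappa+\eps$ and $\|f\|_\infty\le2\sinh\kappa+\eps$.
\item[(iii)] There is a non-empty open interval $I$ such that, for every $\omega\in\T$, the spectrum of $H_\omega$ contains $I$ and is purely absolutely continuous there.
\end{enumerate}
\end{theorem}

One might still expect a discontinuity to force \emph{some} singular spectrum. This is false as well.

\begin{theorem}\label{T3}
For a dense set of irrational $\alpha$, there is a Riemann integrable $f$ with an essential discontinuity such that $H_\omega$ has purely absolutely continuous spectrum for almost every $\omega$.
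\end{theorem}

Here is how these results relate to earlier work. The argument of \cite{DK} finds two different potentials in the hull that agree on a half-line and then applies Kotani's determinism theorem \cite{K89}. The same theorem underlies the results on generic continuous sampling functions in \cite{AD05} and on interval exchanges in \cite{CDK}. Remling \cite{R} extended it to individual potentials. See \cite{D07,D17} for surveys. When $f$ jumps along an entire orbit, the two potentials are merely asymptotic, and determinism gives no contradiction.

In the other direction, Avila \cite{A} disproved the Kotani--Last conjecture, according to which absolutely continuous spectrum requires almost periodicity. His example on the lattice has a weakly mixing base and an absolutely continuous component. Counterexamples with purely absolutely continuous spectrum are known in the continuum \cite{A,DY} and among general Jacobi matrices \cite{VY}; see also \cite{DLS,YZ}. Theorem~\ref{T3} gives one among discrete Schr\"odinger operators, where we know of no earlier example.

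We turn to general dynamics, in the setting of \cite{DK}. Thus $\Omega$ is a compact metric space, $T$ is a homeomorphism of $\Omega$ with an ergodic probability measure $\mu$, and $f:\Omega\to\R$ is bounded and measurable. The operator $H_\omega$ has potential $V_\omega(n)=f(T^n\omega)$, and \eqref{osc} makes sense for $\omega\in\supp\mu$. With $A_n(E,\omega)$ the transfer matrix across the sites $0,\dots,n-1$, set
$$
\Gamma(E)=\lim_{n\to\infty}\frac1n\log\esssup_\omega\|A_n(E,\omega)\|,\qquad \Gamma_*=\sup_{E\in J}\Gamma(E).
$$
The bounds on $\gamma_*$ mentioned above hold for $\Gamma_*$ too.

\begin{theorem}\label{T4}
Suppose that $\omega_0\in\supp\mu$, that $\osc(f,\omega_0)>0$, and that $\osc(f,T^{-n}\omega_0)=O(e^{-cn})$ as $n\to+\infty$ for some $c>2\Gamma_*$. Then almost surely the absolutely continuous spectrum of $H_\omega$ is empty.
\end{theorem}

This contains the main theorem of \cite{DK}, whose hypothesis makes the oscillation vanish for all $n\ge1$. The construction behind Theorem~\ref{T2} also works in general.

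\begin{theorem}\label{T5}
Suppose that $\mu$ has no atoms. There are a measurable $f$, of arbitrarily small sup norm, and a non-empty open interval $I$ with the following property. On a set of full measure, the map $\omega\mapsto V_\omega$ is injective, and the spectrum of $H_\omega$ contains $I$ and is purely absolutely continuous there.
\end{theorem}

\noindent\textit{Remark.} So a potential process with absolutely continuous spectrum can be isomorphic to any aperiodic ergodic system, for instance to a Bernoulli shift. Avila \cite{A} raised the question whether some natural condition on the dynamics prevents absolutely continuous spectrum. Theorem~\ref{T5} shows that no measure-theoretic condition does. A preprint of Avila and Damanik entitled \emph{Deterministic delocalization} is cited in \cite{AD26}. We have not seen it and cannot say whether it overlaps with our constructions.

\medskip

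Section~2 collects the known results that we use. In Section~3 we strengthen Kotani's theorem: in the presence of absolutely continuous spectrum, two potentials in the hull that approach each other fast enough at $-\infty$ are equal. In Section~4 we place bumps at irregular positions and adjust three values of the potential at each bump, so that waves in a narrow band pass without reflection. Section~5 proves Theorem~\ref{T3} by periodic approximation.

\section{Background From Kotani Theory}

Let $X$ be the support, in the product topology, of the distribution of $V_\omega$. It is compact and shift invariant. Write $H(V)$ for the operator with potential $V$. By strong approximation, $\sigma(H(V))\subset\Sigma$ for all $V\in X$. Put
$$
S_V(n,z)=\begin{pmatrix}z-V(n)&-1\\1&0\end{pmatrix}.
$$
Let $M_V(n,m;z)$ be the matrix that sends $(u(m),u(m-1))^t$ to $(u(n),u(n-1))^t$ for solutions of $H(V)u=zu$, so that $M_V(n+1,n;z)=S_V(n,z)$.

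For $V\in X$ and $z\notin J$, let $u_\pm$ be the solutions that are square summable at $\pm\infty$, and define
$$
m^V_+(n,z)=\frac{u_+(n)}{u_+(n-1)},\qquad m^V_-(n,z)=\frac{u_-(n-1)}{u_-(n)} .
$$
These are diagonal resolvent entries of half-line restrictions of $H(V)$. Each has the form $\int(z-x)^{-1}d\varrho(x)$ for a probability measure $\varrho$ on $J$, and so is holomorphic and non-zero on $\C\setminus J$. The two functions $m^V_\pm(0,\cdot)$ determine $V$.

Let $\cZ=\{E\in\R:\gamma(E)=0\}\subset\Sigma$, and let $N$ be the integrated density of states. Recall that $\supp dN=\Sigma$ and that $\gamma(z)=\int\log|z-x|\,dN(x)$ by the Thouless formula. We write $|\cdot|$ for Lebesgue measure.

\begin{lemma}[Ishii, Pastur, Kotani; see \cite{K89} and {\cite[\S\S2--3]{D07}}]\label{refl}
If $|\cZ|=0$, there is almost surely no absolutely continuous spectrum. Every $V\in X$ is reflectionless on $\cZ$, that is,
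$$
m_+^V(0,E+i0)\,\overline{m_-^V(0,E+i0)}=1\quad\text{for a.e. }E\in\cZ .
$$
\end{lemma}

\begin{lemma}[Kotani; see \cite{K97} and {\cite[\S2]{D07}}]\label{pure}
For a.e.\ $E\in\cZ$ we have $\pi N'(E)=\lim_{\eta\downarrow0}\gamma(E+i\eta)/\eta$. If $\int_\cZ N'(E)\,dE=1$, the spectrum is almost surely purely absolutely continuous.
\end{lemma}

We also need two facts about individual bounded potentials.

\begin{lemma}[Last--Simon \cite{LS}]\label{ls}
If $V$ is a pointwise limit of translates of $W$, then $\sigma_{\rm ac}(H(W))\subset\sigma_{\rm ac}(H(V))$.
\end{lemma}

\begin{lemma}[Subordinacy theory; see \cite{G,S}]\label{bdd}
If all solutions of $H(V)u=Eu$ are bounded for each $E$ in an open interval $I$, then $I\subset\sigma(H(V))$ and the spectrum is purely absolutely continuous on $I$.
\end{lemma}

\section{Excluding Absolutely Continuous Spectrum}

We first prove the strengthened determinism theorem, then Theorem~\ref{T4}, and then Theorem~\ref{T1}. The matrices $K_n$ below are the unstable holonomies of hyperbolic dynamics \cite{BGV}. Their analytic dependence on the energy was exploited in \cite{ADZ}, over subshifts of finite type. Here we show that they extend to bounded entire functions.

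\begin{prop}\label{rigid}
Suppose that $|\cZ|>0$ and $c>2\Gamma_*$. If $V,W\in X$ and $V(n)-W(n)=O(e^{-c|n|})$ as $n\to-\infty$, then $V=W$.
\end{prop}

\begin{proof}
Fix $g$ with $\Gamma_*<g<c/2$. For each $E\in J$ there is an $n$ such that all $n$-step transfer matrices of potentials in $X$ have norm less than $e^{gn}$. This persists for complex energies near $E$. By submultiplicativity and compactness, there is an open rectangle $\cU\supset J$, symmetric about $\R$, on which
$$
\|M_V(n,m;z)\|+\|M_W(n,m;z)\|\le Ce^{g|n-m|}\quad\text{for all }n,m .
$$
For $n\le0$ and $z\in\cU$, define
$$
K_n(z)=\lim_{m\to-\infty}M_W(n,m;z)\,M_V(m,n;z).
$$
The terms with indices $m-1$ and $m$ differ by
$$
M_W(n,m;z)\begin{pmatrix}0&V(m-1)-W(m-1)\\0&0\end{pmatrix}M_V(m,n;z),
$$
which has norm $O(e^{2g(n-m)-c|m|})$. So the limit exists and is holomorphic on $\cU$. It has determinant one, it is real for real $z$, and
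\begin{equation}\label{K}
\|K_n-I\|\le Ce^{-c|n|},\qquad K_{n+1}S_V(n)=S_W(n)K_n .
\end{equation}

For $z\notin J$, consider the matrix
$$
P_V(n,z)=\begin{pmatrix}m_+^V(n,z)&1\\1&m_-^V(n,z)\end{pmatrix}.
$$
Its columns $p_+^V(n,z)$ and $p_-^V(n,z)$ are proportional to the data of $u_+$ and $u_-$, so it is invertible. By \eqref{K}, the matrices $K_n$ carry a solution for $V$ that is square summable at $-\infty$ to such a solution for $W$. Hence $K_0p_-^V(0,z)$ is parallel to $p_-^W(0,z)$ on $\cU\setminus J$.

Now take boundary values and complex conjugates. Since $K_0(E)$ is real, Lemma~\ref{refl} shows that the holomorphic function
$$
\det\bigl[K_0(z)p_+^V(0,z),\ p_+^W(0,z)\bigr]
$$
has non-tangential limit zero from above at a.e.\ point of $\cZ$. By the Luzin--Privalov uniqueness theorem it vanishes on the upper half of $\cU$, and therefore on the connected set $\cU\setminus J$. Together with \eqref{K}, this gives
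\begin{equation}\label{D}
K_nP_V(n)=P_W(n)D_n\quad\text{on }\cU\setminus J,\quad n\le0,
\end{equation}
for certain diagonal matrices $D_n(z)$.

On a compact subset of $\cU\setminus J$, the moduli of the $m$-functions are bounded above and below, uniformly in $n$. The off-diagonal entries of \eqref{D} then give $D_n=I+O(e^{-c|n|})$, and the diagonal entries give
\begin{equation}\label{ratio}
m_\pm^W(n,z)/m_\pm^V(n,z)=1+O(e^{-c|n|}).
\end{equation}
These quotients are holomorphic on $\widehat\C\setminus J$ and equal $1$ at infinity. By the maximum principle, applied outside small contours around $J$, the estimate \eqref{ratio} holds locally uniformly on all of $\widehat\C\setminus J$.

The definitions give
$$
S_V(n)P_V(n)=P_V(n+1)\Theta_V(n),\qquad \Theta_V(n)=\diag\bigl(m^V_+(n),\,1/m^V_-(n+1)\bigr).
$$
So $D_{n+1}=\Theta_W(n)\Theta_V(n)^{-1}D_n$ by \eqref{K} and \eqref{D}. As $D_n\to I$,
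$$
D_0=\prod_{n<0}\Theta_W(n)\Theta_V(n)^{-1}.
$$
By \eqref{ratio}, this product is holomorphic on $\widehat\C\setminus J$ and equals $I$ at infinity. The same is then true of $P_W(0)D_0P_V(0)^{-1}$, which agrees with $K_0$ on $\cU\setminus J$. Thus $K_0$ extends to an entire function that tends to $I$ at infinity, and so $K_0\equiv I$. Now \eqref{D} yields $m_\pm^V(0,\cdot)=m_\pm^W(0,\cdot)$, whence $V=W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
Let $l_+>l_-$ be the essential upper and lower limits of $f$ at $\omega_0$. Fix a countable base for the topology of $\Omega$. Almost every $\omega$ has the following two properties: $V_\omega\in X$, and whenever $T^n\omega$ lies in a basic set $B$, the value $f(T^n\omega)$ lies between $\essinf_Bf$ and $\esssup_Bf$.

We may choose points $\omega_k^\pm\to\omega_0$ with these properties such that $f(\omega_k^\pm)\to l_\pm$. Along a subsequence their potentials converge, to $V$ and $W$ in $X$, say. Then $V(0)\neq W(0)$. Continuity of $T^n$ gives $|V(n)-W(n)|\le\osc(f,T^n\omega_0)$ for every $n$. Proposition~\ref{rigid} forces $|\cZ|=0$, and Lemma~\ref{refl} completes the proof.
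\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
For fixed $n$ and $E$, the function $\log\|A_n(E,\cdot)\|$ is Riemann integrable. Its averages along the rotation by $n\alpha$ therefore converge uniformly to its integral. Submultiplicativity gives $\Gamma(E)\le\frac1n\int\log\|A_n(E,\omega)\|\,d\omega$, so $\Gamma=\gamma$. Theorem~\ref{T4} now proves the claim for almost every $\omega$.

To reach every $\omega$ we argue as in \cite{DK}. Since $f$ is continuous almost everywhere, there is an $\omega_1$ with $\sigma_{\rm ac}(H_{\omega_1})=\emptyset$ whose orbit consists of continuity points. All orbits are dense, so $V_{\omega_1}$ is a limit of translates of any given $V_\omega$. Apply Lemma~\ref{ls}.
\end{proof}

\section{An Interval of Absolutely Continuous Spectrum}

Theorems~\ref{T2} and~\ref{T5} follow from a statement about individual potentials. Given a large integer $\ell$, a \emph{configuration} is a set $\cT=\{t_m:m\in\Z\}\subset\Z$ with
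$$
L_m:=t_{m+1}-t_m-2\in\{\ell,\ell+1\},
$$
together with a label $s_m\in[0,1]$ attached to each $t_m$. The labels are needed only for Theorem~\ref{T5}.

\begin{prop}\label{main}
Let $0<\eps<\kappa$. For every sufficiently large $\ell$ there are a non-empty open interval $I$, a constant $C$, and an injective Borel map from configurations to potentials $V$, commuting with translations, such that:
\begin{enumerate}
\item[(a)] $|V(n)-2\sinh\kappa\cdot 1_\cT(n)|\le\eps$ for all $n$;
\item[(b)] if two configurations agree on $[n-D,n+D]$, their potentials differ at $n$ by at most $Ce^{-(2\kappa-\eps)D}$;
\item[(c)] for $E\in I$, all solutions of $H(V)\phi=E\phi$ are bounded.
\end{enumerate}
\end{prop}

\begin{proof}
All asymptotic statements refer to $\ell\to\infty$ and are uniform in $m$ and in the configuration. Put
$$
E_0=2\cosh\kappa,\qquad Q=(1-e^{-2\kappa})^{-1},\qquad \Lambda=e^{2\kappa}+2Q,
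$$
$$
r=\ell^{-2},\qquad a=\frac{\sinh\kappa}{\sinh\ell\kappa},\qquad \rho=\frac a{r\Lambda}.
$$
Here $E_0$ is the eigenvalue created by a single bump of height $2\sinh\kappa$. Note that $\log\rho=-\kappa\ell+O(\log\ell)$.

\smallskip
\textit{Step 1: Between the bumps.} For $t_m+2\le n\le t_{m+1}-2$, let
$$
V(n)=\eta_m:=E_0-2\cosh(\kappa\ell/L_m)+rs_m=O(1/\ell).
$$
On a small fixed disc about $E_0$, define $k_m(z)$ near $\kappa$ by $2\cosh k_m=z-\eta_m$, and set
$$
a_m(z)=\frac{\sinh k_m}{\sinh(L_mk_m)},\qquad c_m(z)=\frac{\sinh((L_m-1)k_m)}{\sinh(L_mk_m)} .
$$
Write $\phi_m^\pm=\phi(t_m\pm1)$. Any values $\phi_m^+$ and $\phi_{m+1}^-$ extend uniquely so that $H\phi=z\phi$ holds at the sites between them, and then
\begin{equation}\label{interp}
\phi(t_m+2)=c_m\phi_m^++a_m\phi_{m+1}^-,\qquad \phi(t_{m+1}-2)=a_m\phi_m^++c_m\phi_{m+1}^- .
\end{equation}
Let $z=E_0+r\xi$. Uniformly for complex $|\xi|\le4$,
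\begin{equation}\label{gh}
g_m(\xi):=\frac{a_m(z)}a\to1,\qquad h_m(\xi):=\xi-\frac{c_m(z)-c_m(E_0)}r\to Q\xi .
\end{equation}
The first limit holds because $L_mk_m=\ell\kappa+O(1/\ell)$. The second holds because $c_m-e^{-k_m}\to0$ on the fixed disc, so that $c_m'(z)\to-e^{-\kappa}/(2\sinh\kappa)=1-Q$.

\smallskip
\textit{Step 2: The equation at a bump.} We express the remaining values of $V$ through real unknowns $A_m,B_m,b_m$:
\begin{equation}\label{Vdef}
\begin{gathered}
V(t_m+1)=E_0-c_m(E_0)-A_m^{-1},\qquad V(t_m-1)=E_0-c_{m-1}(E_0)-B_m^{-1},\\
V(t_m)=E_0-A_m-B_m-rb_m .
\end{gathered}
\end{equation}
We seek a solution with non-zero ratios $R_m=\phi_{m+1}^-/\phi_m^+$. Put
$$
U_m=\Lambda\rho\, g_mR_m-h_m,\qquad \tilde U_m=\Lambda\rho\, g_{m-1}R_{m-1}^{-1}-h_{m-1}.
$$
By \eqref{interp}, the eigenvalue equations at $t_m+1$ and $t_m-1$ read
\begin{equation}\label{sides}
\phi(t_m)=(A_m^{-1}-rU_m)\phi_m^+=(B_m^{-1}-r\tilde U_m)\phi_m^- .
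\end{equation}
The equation at $t_m$, namely $\phi_m^++\phi_m^-=(z-V(t_m))\phi(t_m)$, then becomes
\begin{equation}\label{bump}
\frac{A_m^2U_m}{1-rA_mU_m}+\frac{B_m^2\tilde U_m}{1-rB_m\tilde U_m}=\xi+b_m .
\end{equation}
Conversely, non-zero numbers $R_m$ that satisfy \eqref{bump} for all $m$, with non-zero denominators, define a solution $\phi$ through \eqref{interp} and \eqref{sides}.

We must solve \eqref{bump} for an interval of $\xi$, with $A_m,B_m,b_m$ independent of $\xi$. To do so we set
\begin{equation}\label{ansatz}
\zeta=\rho w,\qquad \tilde\zeta=\rho/w,\qquad \xi=\zeta+\tilde\zeta,\qquad R_m=w\exp(u_m^+-u_{m+1}^-),
\end{equation}
where $u_m^+$ and $u_m^-$ are power series without constant term in $\zeta$ and $\tilde\zeta$, respectively. The equations for different $m$ will be coupled only through the small number $\zeta\tilde\zeta=\rho^2$.

\smallskip
\textit{Step 3: Solving at one bump.} Let $\mathcal A$ be the real space $\ell^1(\Z)$, with standard basis $e_j$. For $\tau\in(-1,1)$, define a product on $\mathcal A$ by
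$$
e_je_k=\begin{cases}e_{j+k},&jk\ge0,\\ \tau^{\min(|j|,|k|)}e_{j+k},&jk<0.\end{cases}
$$
This is multiplication of power series in $\zeta=e_1$ and $\tilde\zeta=e_{-1}$ subject to $\zeta\tilde\zeta=\tau$. It makes $\mathcal A$ a commutative Banach algebra with unit $e_0$. As a bounded bilinear map, the product is a norm convergent power series in $\tau$. Put $\xi=\zeta+\tilde\zeta$. For $u\in\mathcal A_0:=\ell^1(\Z\setminus\{0\})$, let $u^+$ and $u^-$ be its parts with positive and negative indices.

Take as variables $x=(u,A,B,b)\in\mathcal A_0\times\R^3$, $y\in\mathcal A_0$, $\tau$, and $d=(r,g,\tilde g,h,\tilde h)\in\R\times\mathcal A^4$. In this step they are all independent. Define
$$
U=\Lambda\zeta g\exp(u^+-y^-)-h,\qquad \tilde U=\Lambda\tilde\zeta\tilde g\exp(u^--y^+)-\tilde h,
$$
$$
F(x,y,\tau,d)=A^2U(1-rAU)^{-1}+B^2\tilde U(1-rB\tilde U)^{-1}-\xi-b .
$$
The map $F$ takes values in $\mathcal A$ and is smooth near the point
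$$
x_*=(0,e^{-\kappa},e^{-\kappa},0),\qquad y=0,\qquad\tau=0,\qquad d_*=(0,1,1,Q\xi,Q\xi).
$$
It vanishes at this point, since $e^{-2\kappa}(\Lambda-2Q)=1$. Its $x$-derivative there sends $(\dot u,\dot A,\dot B,\dot b)$ to
$$
\Lambda e^{-2\kappa}(\zeta\dot u^++\tilde\zeta\dot u^-)+2e^{-\kappa}\bigl[\dot A(\Lambda\zeta-Q\xi)+\dot B(\Lambda\tilde\zeta-Q\xi)\bigr]-\dot b .
$$
The first term maps $\mathcal A_0$ isomorphically onto the closed span of the $e_j$ with $|j|\ge2$. The last term accounts for $e_0$. The bracket maps onto the span of $e_{\pm1}$, because its matrix has eigenvalues $\Lambda$ and $\Lambda-2Q\ne0$. So the derivative is an isomorphism.

The implicit function theorem gives $\delta>0$ such that, if $\|y\|$, $|\tau|$ and $\|d-d_*\|$ are at most $\delta$, the equation $F=0$ has a unique solution $x=\Psi(y,\tau,d)$ near $x_*$. We may assume that the first and second derivatives of $\Psi$ are bounded.

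When $\tau=0$ we have $\zeta y^-=\tilde\zeta y^+=0$, so $F$ does not depend on $y$. By uniqueness, neither does $\Psi(y,0,d)$. Consequently
\begin{equation}\label{Psi}
\|\partial_y\Psi\|\le C_0|\tau|,\qquad \|\Psi-x_*\|\le C_0\bigl(|\tau|+\|d-d_*\|\bigr),
\end{equation}
where $\delta$ and $C_0$ depend only on $\kappa$. (Product spaces carry the sum norm.)

\smallskip
\textit{Step 4: Solving at all bumps.} Now fix $\tau=\rho^2$ and $r=\ell^{-2}$, and put
$$
d_m=\bigl(r,g_m(\xi),g_{m-1}(\xi),h_m(\xi),h_{m-1}(\xi)\bigr).
$$
The functions are applied to $\xi\in\mathcal A$ through their Taylor series, which have real coefficients. Since $\|\xi\|=2$, Cauchy's estimates and \eqref{gh} give $d_m\to d_*$. Consider the system
\begin{equation}\label{system}
x_m=\Psi(u_{m-1}^++u_{m+1}^-,\tau,d_m),\qquad x_m=(u_m,A_m,B_m,b_m),\quad m\in\Z .
\end{equation}
By \eqref{Psi}, for large $\ell$ the right-hand side maps the set $\{\sup_m\|x_m-x_*\|\le\delta/2\}$ into itself, with Lipschitz constant at most $2C_0\tau<1$. So \eqref{system} has a unique solution in this set, and $\sup_m\|x_m-x_*\|\to0$.

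Define $V$ by Step~1 and \eqref{Vdef}. This assignment commutes with translations, by uniqueness. It is Borel, because the solution is a uniform limit of iterates. We have
$$
V(t_m\pm1)\to E_0-e^{-\kappa}-e^{\kappa}=0,\qquad V(t_m)\to E_0-2e^{-\kappa}=2\sinh\kappa ,
$$
which proves (a). For large $\ell$ we recover $\cT$ as $\{n:V(n)>\sinh\kappa\}$, and then $s_m$ from $V(t_m+2)$. Thus the assignment is injective.

Suppose two configurations have the same $d_j$ for $|j-m|<p$. Applying \eqref{system} and \eqref{Psi} $p$ times shows that their values of $x_m$ differ by at most $\delta(2C_0\tau)^p$. Now $d_j$ depends only on the configuration in $[t_{j-1},t_{j+1}]$. Hence in (b) we can take $p\ge D/(\ell+3)-O(1)$. Since $\log(2C_0\tau)=-2\kappa\ell+O(\log\ell)$, this proves (b).

\smallskip
\textit{Step 5: Bounded solutions.} Let $w=e^{i\theta}$ with $\pi/4<\theta<3\pi/4$. The map $e_j\mapsto\rho^{|j|}w^j$ is a homomorphism $\mathcal A\to\C$ of norm one. It turns the equations $F=0$ expressed by \eqref{system} into \eqref{bump}, with $R_m$ as in \eqref{ansatz}, at the real energy $E=E_0+2r\rho\cos\theta$. Let $I$ be the interval of these energies.

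We obtain a solution $\phi$ with $R_m=e^{i\theta}+o(1)$, so $\Im R_m\ge1/2$. The quantity $\Im\bigl(\phi(n+1)\overline{\phi(n)}\bigr)$ does not depend on $n$. By \eqref{interp}, its value at $n=t_m+1$ is
$$
a_m(E)\,|\phi_m^+|^2\,\Im R_m .
$$
It is non-zero, so $\phi$ and $\bar\phi$ are linearly independent. As $a_m(E)\ge a/2$, it also follows that $\phi_m^+$ is bounded in $m$. By \eqref{sides}, so is $\phi(t_m)$. The gaps of $\cT$ are bounded, and hence $\phi$ is bounded. This proves (c).
\end{proof}

To produce configurations from a dynamical system, fix for each integer $n\ge n_0:=(\ell+2)(\ell+3)$ one way of writing $n$ as an ordered sum of terms $\ell+2$ and $\ell+3$. Let $B\subset\Omega$ be a set whose return times are at least $n_0$. If the orbit of $\omega$ visits $B$ infinitely often in both directions, subdivide each interval between consecutive visits by this rule. Call the resulting set $\cT(\omega)$. Then $\cT(T\omega)=\cT(\omega)-1$.

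\begin{proof}[Proof of Theorem~\ref{T5}]
Take $\kappa$ and $\eps$ small. As $\mu$ is ergodic and has no atoms, its support contains a non-periodic point. Let $B$ be a sufficiently small ball about this point. Then $\cT(\omega)$ is defined on an invariant set of full measure. Use the labels $s_m=\iota(T^{t_m}\omega)$, where $\iota:\Omega\to[0,1]$ is a Borel injection.

Let $V$ be the potential given by Proposition~\ref{main} and put $f(\omega)=V(0)$, with $f=0$ on the remaining null set. Then $V_\omega=V$. This potential determines the configuration, and hence $\omega$. The spectral statement follows from (c) and Lemma~\ref{bdd}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Apply Proposition~\ref{main} with a small $\eps'\le\eps$ in place of $\eps$. Let $B=[0,j\alpha\bmod1)$ with $j\neq0$ chosen so that $B$ is short enough. Every orbit visits $B$ with uniformly bounded gaps, so $\cT(\omega)$ is defined for all $\omega$. Take all labels equal to zero and define $f$ as in the previous proof. Then (iii) holds by Lemma~\ref{bdd}.

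Let $\mathcal P_n$ be the partition of $\T$ into arcs, closed on the left and open on the right, by the points $i\alpha$ with $|i|\le n$. There is a constant $n_1$ such that $\cT(\omega)\cap[-n+n_1,n-n_1]$ is constant on each arc of $\mathcal P_n$. By (b), the values of $f$ on any one such arc differ by $O(e^{-(2\kappa-\eps)n})$. This gives continuity off the orbit of $0$, as well as the bound on $\osc(f,n\alpha)$.

Let $f_n$ be the step function on $\mathcal P_n$ that agrees with $f$ at the left endpoints. Then $f_n\to f$ uniformly, and $f_{n+1}-f_n$ has variation $O(ne^{-(2\kappa-\eps)n})$. So $f$ has bounded variation. The set $\{\omega:0\in\cT(\omega)\}$ is a non-empty proper subset of $\T$, and it is a union of arcs of $\mathcal P_{n_1}$. By (a), $f$ jumps at its boundary points. After translating $f$ by a multiple of $\alpha$, one of these points is $0$. This proves (i).

It remains to bound $\gamma_*$. Let $H^0$ have potential $2\sinh\kappa\cdot1_\cT$, and let $\psi(n)=\sum_me^{-\kappa|n-t_m|}$. Then
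$$
(H^0-E_0)\psi=2\sinh\kappa\cdot 1_\cT\,(\psi-1)\le o(1)\,\psi .
$$
The Schur test gives $H^0\le E_0+o(1)$, and clearly $H^0\ge-2$. So $J\subset[-2-2\eps',E_0+2\eps']$ for large $\ell$.

Choose $n$, depending only on $\kappa$ and $\eps$, such that the $n$-step transfer matrices of the zero potential have norm less than $e^{(\kappa+\eps/2)n}$ on $[-2,E_0]$. If $\eps'$ is small enough, the same bound holds for $V_\omega$, for all $E\in J$, on every block of length $n$ that misses $\cT(\omega)$. The other blocks have density $O(n/\ell)$, and their transfer matrices are bounded independently of $\ell$. Hence $\gamma_*\le\kappa+\eps$ for large $\ell$. The bound on $\|f\|_\infty$ follows from (a).
\end{proof}

\section{Purely Absolutely Continuous Spectrum}

We prove Theorem~\ref{T3} by repeatedly reparametrizing the circle with maps that commute with a rational rotation. This follows the scheme of Anosov and Katok \cite{AK} and is related to the slow deformations of \cite{A}. Analyticity at each stage will give control of the whole spectrum.

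For real analytic $f:\T\to\R$ and $\beta\in\R$, let $A^{f,\beta}_n(E,\omega)$ denote the transfer matrices of the potential $f(\omega+n\beta)$. For $\beta=p/q$ in lowest terms, put
$$
t^{f,\beta}(E,\omega)=\tr A^{f,\beta}_q(E,\omega),\qquad S(f,\beta)=\Bigl\{E\in\R:\min_{\omega\in\T}|t^{f,\beta}(E,\omega)|\le2\Bigr\}.
$$
The trace is $1/q$-periodic in $\omega$, and $S(f,\beta)$ is the union of the spectra over all phases.

Call $(f,\beta)$ \emph{good} if there is a $y>0$ such that $f$ is holomorphic near the strip $|\Im\omega|\le y$ and $A_q^{f,\beta}(E,\omega)$ has spectral radius less than $e^{qy}$ for all $E\in S(f,\beta)$ and all $\omega$ in this strip. A \emph{neighbor} of $\beta$ is a fraction $\tilde\beta=\tilde p/\tilde q$ with $|\tilde pq-p\tilde q|=1$. There are neighbors with arbitrarily large denominator.

The next lemma uses two known devices. The Fourier estimate of the trace is a form of Avila's generalized Chambers formula; see \cite{JM}. The repeated conjugation in part (d) is due to Fayad and Krikorian \cite{FK}.

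\begin{lemma}\label{step}
Let $(f,\beta)$ be good and let $\varphi$ be a real trigonometric polynomial. For a neighbor $\tilde\beta$ of $\beta$, put $\tilde f(\omega)=f(\omega+\varphi(\tilde q\omega))$, $\tilde t=t^{\tilde f,\tilde\beta}$ and $\tilde S=S(\tilde f,\tilde\beta)$. As $\tilde q\to\infty$:
\begin{enumerate}
\item[(a)] $\tilde S$ eventually lies in any given neighborhood of $S(f,\beta)$;
\item[(b)] $\sup\{|\tilde t(E,\omega)-\tilde t(E,0)|:E\in\tilde S,\ \omega\in\T\}\to0$;
\item[(c)] $(\tilde f,\tilde\beta)$ is eventually good;
\item[(d)] if $G\subset\R$ is compact and $|t^{f,\beta}|<2$ on $G\times\T$, then the measure of $\{E\in G:|\tilde t(E,0)|>2\}$ tends to zero.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $h(\omega)=\omega+\varphi(\tilde q\omega)$ takes $\T$ onto itself and commutes with the rotation by $\tilde\beta$. Therefore
$$
A_n^{\tilde f,\tilde\beta}(E,\omega)=A_n^{f,\tilde\beta}(E,h(\omega)),\qquad \tilde S=S(f,\tilde\beta).
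$$
For a $C^1$ function, the union of the spectra depends continuously on the frequency in the Hausdorff metric \cite{AMS}. This proves (a).

Let $y$ be as in the definition of a good pair. We have $A^{f,\beta}_{jq}=(A^{f,\beta}_q)^j$. By compactness, there is a $j$ for which this matrix has norm less than $e^{jqy}$ for all $E\in S(f,\beta)$ and $|\Im\omega|\le y$. The inequality persists for nearby energies and frequencies. So, for large $\tilde q$,
$$
\|A_n^{f,\tilde\beta}(E,\omega)\|\le Ce^{ny}\qquad(n\ge0,\ E\in\tilde S,\ |\Im\omega|\le y),
$$
with $C$ independent of $\tilde q$. Expand $t^{f,\tilde\beta}(E,\omega)=\sum_l t_l(E)e^{2\pi il\tilde q\omega}$. Shifting the contour of integration gives $|t_l(E)|\le2Ce^{\tilde qy(1-2\pi|l|)}$. Hence
\begin{equation}\label{flat}
t^{f,\tilde\beta}(E,\omega)=t_0(E)+O(e^{-2\tilde qy})\qquad(E\in\tilde S,\ |\Im\omega|\le y/2),
\end{equation}
which proves (b).

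Choose $\eta>0$, independent of $\tilde q$, such that $|\Im\varphi(\theta)|\le y/4$ for $|\Im\theta|\le\eta$. Put $\tilde y=\eta/\tilde q$. For large $\tilde q$, the map $h$ sends the strip $|\Im\omega|\le\tilde y$ into $|\Im\omega|\le y/2$. By \eqref{flat}, for $E\in\tilde S$ the values of $\tilde t(E,\cdot)$ on the first strip lie within $o(1)$ of $[-2,2]$. The spectral radius is therefore $1+o(1)$, which is less than $e^\eta=e^{\tilde q\tilde y}$. This proves (c).

For (d), let $\delta=q(\tilde\beta-\beta)=\pm1/\tilde q$. Let $E\in G$; all estimates will be uniform in $E$. The matrices $M(\omega)=A_q^{f,\tilde\beta}(E,\omega)$ generate the $q$-step cocycle over $\omega\mapsto\omega+\delta$. For large $\tilde q$, they are bounded in $C^2$ and their traces lie in a fixed compact subset of $(-2,2)$.

For an elliptic $M\in{\rm SL}(2,\R)$, let $\mathcal B(M)\in{\rm SL}(2,\R)$ be the upper triangular matrix with positive diagonal that sends $i$ to the fixed point of $M$ in the upper half-plane. Then $\mathcal B$ is smooth, $\mathcal B(M)^{-1}M\mathcal B(M)$ is a rotation, and $\mathcal B=I$ on elliptic rotations. With $B_0(\omega)=\mathcal B(M(\omega))$, the function
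$$
M_1(\omega)=B_0(\omega+\delta)^{-1}M(\omega)B_0(\omega)
$$
is $O(\delta)$-close in $C^1$ to a family of uniformly elliptic rotations. So $B_1=\mathcal B(M_1)$ equals $I+O(\delta)$ in $C^1$, and
$$
\|B_1(\omega+\delta)^{-1}M_1(\omega)B_1(\omega)\|=\|B_1(\omega+\delta)^{-1}B_1(\omega)\|=1+O(\delta^2).
$$
It follows that the $\tilde q$-periodic operator $H$ with potential $\tilde f(n\tilde\beta)$ has Lyapunov exponent $g=O(\tilde q^{-2})$ at $E$.

Take a Floquet solution $e^{gn}v(n)$ with $|v|$ periodic. Then
$$
[(H-E)v](n)=(1-e^g)v(n+1)+(1-e^{-g})v(n-1),
$$
and truncating $v$ gives $\dist(E,\sigma(H))\le2(e^g-1)=O(\tilde q^{-2})$. Since $\sigma(H)$ consists of at most $\tilde q$ intervals, $|G\setminus\sigma(H)|=O(1/\tilde q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $\beta_0$ be any rational number and let $f_0(\omega)=\lambda\cos2\pi\omega$. For small $\lambda>0$ this pair is good with $y=1$, by continuity from $\lambda=0$. We will construct good pairs $(f_k,\beta_k)$, with $\beta_k=p_k/q_k$, such that $\beta_{k+1}$ is a neighbor of $\beta_k$ and
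$$
f_{k+1}(\omega)=f_k\bigl(\omega+\varphi_k(q_{k+1}\omega)\bigr).
$$
At each stage we choose $\varphi_k$ first and $q_{k+1}$ second.

\smallskip
\textit{Choice of $\varphi_k$.} We maintain numbers $x_k$ and $d_k>0$, beginning with $x_0=0$ and $d_0=1/2$, such that $f_k(x_k)>\lambda/2$ and $f_k(x_k+d_k)<-\lambda/2$. For $k\ge1$ we also require $d_k\le d_{k-1}/2$ and
\begin{gather}
f_k>\tfrac\lambda2\ \text{ on }[x_k-10d_k,x_k],\qquad f_k<-\tfrac\lambda2\ \text{ on }[x_k+d_k,x_k+11d_k],\label{plateau}\\
\int_\T\diam f_k\bigl([\omega-5d_k,\omega+5d_k]\bigr)\,d\omega\le2^{-k}.\label{riem}
\end{gather}

Take $0<\vartheta<1/50$ so small that $f_k>\lambda/2$ within distance $2\vartheta$ of $x_k$, that $f_k<-\lambda/2$ within distance $2\vartheta$ of $x_k+d_k$, and that $(22\|f_k'\|_\infty+88\lambda)\vartheta\le2^{-k-1}$. Choose a real trigonometric polynomial $\varphi_k$ with $|\varphi_k|\le2d_k$ everywhere and
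$$
|\varphi_k|\le\vartheta\ \text{ on }[\vartheta,\tfrac12-\vartheta],\qquad |\varphi_k-d_k|\le\vartheta\ \text{ on }[\tfrac12+\vartheta,1-\vartheta].
$$
For any $q_{k+1}>\max(1/\vartheta,1/d_k)$, set
$$
d_{k+1}=\frac{2\vartheta}{q_{k+1}},\qquad x_{k+1}=\frac{\lfloor q_{k+1}x_k\rfloor+\frac12-\vartheta}{q_{k+1}} .
$$
At level $k+1$, both intervals in \eqref{plateau} lie within $\vartheta$ of $x_k$. On them $\varphi_k(q_{k+1}\omega)$ is within $\vartheta$ of $0$ and of $d_k$, respectively. So \eqref{plateau} holds. If $\dist(q_{k+1}\omega,\frac12\Z)\ge11\vartheta$, the integrand in \eqref{riem} at level $k+1$ is at most $\|f_k'\|_\infty(10d_{k+1}+2\vartheta)\le22\vartheta\|f_k'\|_\infty$. The other $\omega$ have measure $44\vartheta$, and there the integrand is at most $2\lambda$. So \eqref{riem} holds as well.

\smallskip
\textit{Choice of $q_{k+1}$.} For $k\ge1$, write $S_k=S(f_k,\beta_k)$ and $\Delta_k(E)=t^{f_k,\beta_k}(E,0)$, and put
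$$
\eps_k=q_k^{-1}+\sup_{S_k\times\T}|t^{f_k,\beta_k}-\Delta_k|,
$$
$$
G_k=\{E\in\R:|\Delta_k(E)|\le2-2\eps_k\},\qquad O_k=\{E\in\R:|\Delta_k(E)|<2+2\eps_k\}.
$$
Then $G_k\subset S_k\subset O_k$, and $|t^{f_k,\beta_k}|<2$ on $G_k\times\T$. Define
$$
w_k(E)=\frac{|\Delta_k'(E)|}{\pi q_k\sqrt{(2+2\eps_k)^2-\Delta_k(E)^2}},\qquad C_k=\max_{1\le j\le k}\ \max_{G_j}w_j .
$$
We take $q_{k+1}\ge3q_k$ so large that $(f_{k+1},\beta_{k+1})$ is good, that $\eps_{k+1}\le2^{-k-1}$, and, if $k\ge1$, that
\begin{equation}\label{choice}
S_{k+1}\subset O_1\cap\dots\cap O_k,\qquad |G_k\setminus G_{k+1}|\le2^{-k}/C_k .
\end{equation}
The first three requirements can be met by Lemma~\ref{step}(a)--(c), since by induction $O_1\cap\dots\cap O_k$ is a neighborhood of $S_k$. The last follows from Lemma~\ref{step}(b),(d) and the bound
$$
\bigl|\{E:2-2\eps<|\Delta(E)|\le2\}\bigr|\le4\arccos(1-\eps),
$$
valid for the discriminant $\Delta$ of any $q$-periodic potential. To see this bound, parametrize each of the $q$ bands by $\Delta(E)=2\cos q\theta$. Then $|dE/d\theta|\le2$, because the Bloch matrix with hopping terms $e^{\pm i\theta}$ has $\theta$-derivative of norm at most $2$.

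\smallskip
\textit{The limit.} Since $|\beta_{k+1}-\beta_k|=1/(q_kq_{k+1})$, the limit $\alpha=\lim\beta_k$ exists and satisfies $0<|\alpha-\beta_k|\le2/(q_kq_{k+1})$. So $\alpha$ is irrational. By taking $q_1$ large, we can make it as close to $\beta_0$ as we wish.

Let $f=\limsup f_k$. As $\sum_{j\ge k}\|\varphi_j\|_\infty\le4d_k$,
$$
f(\omega)\in f_k\bigl([\omega-4d_k,\omega+4d_k]\bigr)\quad\text{for all $\omega$ and $k$.}
$$
By \eqref{riem}, $f_k\to f$ in $L^1$. The pointwise oscillation of $f$ is bounded by the integrand in \eqref{riem} for every $k$, so it vanishes almost everywhere. Thus $f$ is Riemann integrable. By \eqref{plateau}, $f>\lambda/2$ near $x_k-5d_k$ and $f<-\lambda/2$ near $x_k+6d_k$. Hence $\osc(f,x)\ge\lambda$ at any accumulation point $x$ of the sequence $(x_k)$.

\smallskip
\textit{The spectral type.} Let $\Sigma$, $N$, $\gamma$ and $\cZ$ refer to $(f,\alpha)$. Let $dN_j$ be the density of states measure of $(f_j,\beta_j)$, averaged over $\omega$. For each $n$ we have $f_j(\cdot+n\beta_j)\to f(\cdot+n\alpha)$ in $L^1$, with a uniform bound. So the moments of $dN_j$ converge to those of $dN$, and $dN_j\to dN$ weakly. Since $dN_j$ is supported in $S_j$, it follows from \eqref{choice} that $\Sigma\subset\overline{O_k}$ for every $k\ge1$.

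By the Thouless formula, $\int\log|E-x|\,dN_j(x)=0$ for $E\in G_j$. Let $G=\bigcap_{j\ge k}G_j$. The function $x\mapsto\int_G\log|E-x|\,dE$ is continuous, so weak convergence gives $\int_G\gamma(E)\,dE=0$. As $\gamma\ge0$, we conclude from \eqref{choice} that
\begin{equation}\label{most}
|G_k\setminus\cZ|\le2^{1-k}/C_k .
\end{equation}

Let $\mathcal G(x)=\log|x+\sqrt{x^2-1}|\ge0$ be the Green function of $[-1,1]$, and put
$$
v_k(z)=q_k^{-1}\,\mathcal G\bigl(\Delta_k(z)/(2+2\eps_k)\bigr).
$$
This function is continuous and subharmonic on $\C$, vanishes on $\Sigma$, and equals $\log|z|+O(1)$ at infinity. The function $\gamma$ is non-negative, harmonic off $\Sigma$, and has the same growth. By the maximum principle, $v_k\le\gamma$ on $\C$.

For $E\in G_k$, we have $v_k(E+i\eta)/\eta\to\pi w_k(E)$ as $\eta\downarrow0$. So Lemma~\ref{pure} gives $N'\ge w_k$ almost everywhere on $G_k\cap\cZ$. Since $\Delta_k$ maps each of its $q_k$ bands monotonically onto $[-2,2]$, the estimate \eqref{most} yields
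$$
\int_\cZ N'(E)\,dE\ \ge\ \int_{G_k}w_k(E)\,dE-2^{1-k}\ =\ \frac2\pi\arcsin\frac{1-\eps_k}{1+\eps_k}-2^{1-k}.
$$
Letting $k\to\infty$ shows that the left-hand side equals $1$. By Lemma~\ref{pure}, the spectrum is almost surely purely absolutely continuous.
\end{proof}

\noindent\textit{Remark.} None of the potentials in Theorems~\ref{T2} and~\ref{T3} is almost periodic. Indeed, if $f$ is Riemann integrable and $f(\omega+n\alpha)$ is almost periodic, then its frequencies lie in $\Z\alpha+\Z$. The sequence is then sampled from a continuous function with the same Fourier coefficients as $f$, which rules out an essential discontinuity.

We have not decided the borderline case $c=2\gamma_*$ of Theorem~\ref{T1}. Nor do we know whether Theorem~\ref{T3} holds for every irrational $\alpha$, or with $f$ of bounded variation.

\end{document}
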